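\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\var}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\W}{{\mathsf W}}
\newcommand{\dx}{\,dx}
\newcommand{\hg}{\overline\nabla}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sch}{sc}

\title[The limits of Neumann problems in the plane]{The general form of the limit of Neumann problems under boundary variations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

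\begin{abstract}
We determine all strong limits of the Neumann problems for $-\Delta u+u=g$ in $\Om_h$, where $(\Om_h)$ is an arbitrary uniformly bounded sequence of open subsets of $\R^2$. They are exactly the equations $Lu+u=g$ on a measurable set, where $L$ generates a conservative symmetric Markov semigroup and the wave equation for $L$ has propagation speed at most one. No condition expressing planarity has to be added. As a consequence we describe all the boundary terms which appear when $\Om_h\to\Om$ in the Hausdorff complementary topology and $|\Om_h|\to|\Om|$, with no bound on the number of components of the complements. The proof rests on an argument principle for the limit operator, which allows us to replace it locally by planar electrical networks.
\end{abstract}

\maketitle

\section{Introduction}

Given a bounded open subset $\Om$ of $\R^2$ and $g\in L^2(\R^2)$, let $R_\Om g$ be the weak solution of
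\begin{equation}\label{neu}
\begin{cases}-\Delta u+u=g&\text{in }\Om,\\
\partial u/\partial\nu=0&\text{on }\partial\Om,\end{cases}
\end{equation}
extended by zero outside $\Om$. Suppose that $(\Om_h)$ is a uniformly bounded sequence of open sets and that $R_{\Om_h}g$ converges strongly in $L^2(\R^2)$ for every $g$. We ask which equation is solved by the limit. The question arises whenever the domain is itself an unknown, as in shape optimization and in the variational theory of fracture.

Most known results give conditions under which the limit is again of the form (\ref{neu}). Chenais \cite{Che} assumed a uniform cone condition, and Chambolle and Doveri \cite{CD} a bound on the length and on the number of components of the boundaries. Bucur and Varchon \cite{BV} proved that it is enough to have convergence in the Hausdorff complementary topology, convergence of the areas, and a bound on the number of components of the complements. Dal Maso, Ebobisse, and Ponsiglione \cite{DEP} extended this to monotone operators with growth of order $1<p\le2$. A sufficient condition in higher dimension is given in \cite{Gia}.

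If the topology is not controlled, other operators appear. Fine perforations produce homogenized coefficients \cite{CS,MK}, and perforations which concentrate on a hypersurface produce transmission conditions \cite{Mur,Cor}. For Dirichlet conditions all possible limits have been known since the work of Dal Maso and Mosco \cite{DMM}. The lack of a corresponding theorem for Neumann conditions is pointed out in \cite{EP}. We prove such a theorem in the plane.

\begin{theorem}\label{intro1}
Let $R$ be a bounded operator on $L^2(\R^2)$. There is a uniformly bounded sequence of open sets $\Om_h\subset\R^2$ with $R_{\Om_h}g\to Rg$ in $L^2(\R^2)$ for every $g$ if and only if
$$Rg=(I+L)^{-1}(g|_E)\ \text{ in }E,\qquad Rg=0\ \text{ outside }E,$$
where $E$ is a bounded measurable set and $L$ is a nonnegative self-adjoint operator on $L^2(E)$ such that
\begin{itemize}
\item[(i)] $L1=0$ and $e^{-tL}$ preserves positivity;
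\item[(ii)] $\langle\cos(t\sqrt L)u,v\rangle=0$ whenever the supports of $u$ and $v$ are at Euclidean distance greater than $|t|$.
\end{itemize}
The sets $\Om_h$ can be chosen smooth.
\end{theorem}

Thus conservation of mass, the maximum principle, and the speed of waves are the only constraints which survive in the limit. The same class of operators describes the $\Gamma$-limits of the Neumann energies (Theorem \ref{main}).

In the setting of \cite{BV} and \cite{DEP} the answer takes a more familiar form. We call \emph{boundary form} on $\Om$ any lower semicontinuous quadratic form $\B\colon H^1(\Om)\to[0,+\infty]$ which vanishes on $H^1_0(\Om)$ and on constants and satisfies, whenever $\B(u)<+\infty$,
$$\B(0\vee u\wedge1)\le\B(u),\qquad \B(\var u)\le\|\var\|_\infty^2\,\B(u)\quad\forall\var\in C^1_b(\R^2).$$

\begin{theorem}\label{intro2}
Let $\Om$ be a bounded open subset of $\R^2$. Let $(\Om_h)$ be uniformly bounded, with $\Om_h\to\Om$ in the Hausdorff complementary topology and $|\Om_h|\to|\Om|$. Then there are a subsequence and a boundary form $\B$ such that, for every $g$, $R_{\Om_h}g$ converges in $L^2(\R^2)$ to the minimizer of
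$$\int_\Om|\nabla u|^2\dx+\B(u)+\int_\Om|u-g|^2\dx,$$
extended by zero. Conversely, every boundary form is obtained in this way.
\end{theorem}

The theorem of \cite{BV} says that $\B=0$ if the complements have a bounded number of components.

The closest result known to us is due to Camar-Eddine and Seppecher \cite{CES}, who determined the closure of the diffusion functionals in dimension three (see also \cite{Mos}). They use highly conducting wires which pass by each other without touching. Neither device is available here, since our conductivity equals one and wires in the plane cannot cross. The plane is in fact known to impose restrictions, both on networks \cite{CIM,CGV} and on limits of conductivities \cite{BC}. The main point of Theorem \ref{intro1} is that planarity is a \emph{consequence} of (i) and (ii).

The proof of sufficiency has three steps. First, (ii) forces the flux of a solution to be an $L^2$ vector field. Where it has no sources it therefore has a stream function, which plays the role of the conjugate used in \cite{DEP}. We deduce an argument principle, and from it the sign conditions of Curtis, Ingerman, and Morrow \cite{CIM}. So in every small cell the operator $L$ responds to boundary data like a planar network. The link between sign changes, total positivity, and planar networks goes back to \cite{IM,Lam,CGS}.

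Secondly, the network has to be drawn with conductivity at most one. We draw it in coordinates in which stream functions have saddle graphs. A sharp gradient estimate for such graphs shows that there is exactly enough room. Harmonic replacement on small cells was used for a different approximation problem in \cite{IKO}.

Finally, the area of the cell must be attached to the right points of the network. This is delicate where all fluxes vanish. There we use an analytic version of Moore's theorem on triods \cite{Moo}, which shows that almost every point is reached from at most two sides.

We treat only strong limits of the linear problem. Weak limits and nonlinear equations are not considered.

{\small\tableofcontents}

\section{Notation and preliminaries}

We write $K$ for absolute constants, $\D$ for the open unit disc, and $\nabla^\perp v:=(\partial_2v,-\partial_1v)$. Boundary integrals are taken with respect to length. The space $C^1_b(\R^2)$ consists of the $C^1$ functions which are bounded together with their gradients. For the Hausdorff complementary topology we refer to \cite{DEP}.

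\subsection{Forms and Mosco convergence}
A \emph{form} on $L^2(E)$ is a lower semicontinuous quadratic form $\E\colon L^2(E)\to[0,+\infty]$. We identify $L^2(E)$ with a subspace of $L^2(\R^2)$, outside which $\E=+\infty$. The associated bilinear form is denoted by the same letter. The \emph{resolvent} $R_\E g$ is the minimizer of $\E(u)+\|u-g\|_2^2$. Thus $R_\Om$ is the resolvent of $\E_\Om(u):=\int_\Om|\nabla u|^2\dx$, with domain $H^1(\Om)$.

A sequence of forms converges in the sense of Mosco (that is, $\Gamma$-converges to the same limit in the weak and in the strong topology) if and only if the resolvents converge strongly. Moreover, a strong limit of resolvents is the resolvent of a form. We refer to \cite{DM,Mos} for these facts.

A \emph{conductivity} on a bounded open set $G$ is a measurable symmetric matrix field $a$ with $\kappa I\le a\le I$ for some $\kappa>0$. We denote by $R_{G,a}$ the resolvent of $\int_Ga\nabla u\cdot\nabla u\dx$. It is strongly continuous under increasing exhaustions of $G$, and under a.e.\ convergence of $a$ with $\kappa$ fixed.

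\subsection{The class of limit forms}
\begin{definition}
Let $E\subset\R^2$ be bounded and measurable. We denote by $\mathcal N(E)$ the set of forms on $L^2(E)$ such that
\begin{itemize}
\item[($N_1$)] $\E(1_E)=0$;
\item[($N_2$)] $\E(0\vee u\wedge1)\le\E(u)$;
\item[($N_3$)] $\E(\var u)^{1/2}\le\|\var\|_\infty\E(u)^{1/2}+\|u\nabla\var\|_2$ if $\var\in C^1_b(\R^2)$ and $\E(u)<+\infty$.
\end{itemize}
\end{definition}

Such a form is finite on smooth functions, so it has a self-adjoint generator $L$ on $L^2(E)$. For a densely defined form, ($N_1$) and ($N_2$) are equivalent to condition (i) of Theorem \ref{intro1}. In this case there are symmetric positive measures $\Pi_t$ on $E\times E$ with
\begin{equation}\label{kernel}
\int v(x)w(x')\,d\Pi_t=\frac{\langle e^{-tL}v,w\rangle}{2t},\qquad
\E(v)=\lim_{t\to0}\int|v(x)-v(x')|^2d\Pi_t .
\end{equation}

\subsection{Planar networks}\label{nets}
A \emph{network} is a finite graph with positive conductances on the edges and with distinguished boundary nodes $1,\dots,N$. Its \emph{response} $\Lambda(p)$ is the least Dirichlet energy of a function with boundary values $p\in\R^N$. We also write $\Lambda$ for the associated matrix and bilinear form. A network is \emph{planar} if it is drawn in $\overline\D$ with the boundary nodes on $\partial\D$ in cyclic order. Every nonnegative quadratic form on $\R^N$ which vanishes on constants and does not increase under contractions of $\R$ can be written as
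\begin{equation}\label{graph}
\sum_{j<l}c_{jl}(p_j-p_l)^2,\qquad c_{jl}\ge0 .
\end{equation}

A matrix is \emph{totally nonnegative} if all its minors are nonnegative. Let $\sch(x)$ be the number of sign changes of a vector $x$, zeros being ignored. We use three known results.

\begin{itemize}
\item[(T1)] \cite[Theorem 3.4]{Pin} A matrix $T$ is totally nonnegative if $\sch(Tx)\le\sch(x)$ for every $x$, and the first nonzero entries of $Tx$ and $x$ have the same sign whenever equality holds and $Tx\ne0$.
\item[(T2)] \cite{Whi} Let $T$ be totally nonnegative, with first column $(1,\dots,1,0,\dots,0)$ containing $k\ge2$ ones. Subtracting row $k-1$ from row $k$ gives a totally nonnegative matrix.
\item[(T3)] \cite[Theorem 4]{CIM} Let $\Lambda$ be a symmetric $N\times N$ matrix with zero row sums. Assume that, for every cyclic relabelling and every $m<N$, the matrix $(-\Lambda_{lj})$ with rows $l=N,N-1,\dots,m+1$ and columns $j=1,\dots,m$ is totally nonnegative. Then $\Lambda$ is the response of a planar network.
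\end{itemize}

\section{The general form of the limit problem}

The main result of the paper is the following.

\begin{theorem}\label{main}
Let $E\subset\R^2$ be bounded and measurable and let $\E$ be a form on $L^2(E)$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\E$ is the Mosco limit of $\E_{\Om_h}$ for a uniformly bounded sequence of smooth open sets with $|\Om_h\triangle E|\to0$;
\item[(b)] $\E$ is the $\Gamma$-limit in $L^2(\R^2)$ of $\E_{\Om_h}$ for a uniformly bounded sequence of open sets with $|\Om_h\triangle E|\to0$;
\item[(c)] $\E\in\mathcal N(E)$;
\item[(d)] $\E$ is densely defined and its generator satisfies {\rm(i)} and {\rm(ii)} of Theorem~\ref{intro1}.
\end{itemize}
\end{theorem}

Theorem \ref{intro1} follows at once. Indeed, if $R_{\Om_h}$ converges strongly and $D$ is a square containing all the sets $\Om_h$, then $1_{\Om_h}=R_{\Om_h}1_D$ converges in $L^2$ to some $1_E$, and $\E_{\Om_h}$ converges in the sense of Mosco to a form on $L^2(E)$.

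To prove (c)$\Rightarrow$(a) it is enough to reproduce finitely many solutions at a time. Fix $\E\in\mathcal N(E)$ and $g_1,\dots,g_n\in L^2(E)$ with $|g_i|\le1$. Put $u_i:=R_\E g_i$ and $f_i:=g_i-u_i=Lu_i$, so that $|u_i|\le1$ and $|f_i|\le2$. We choose Borel representatives $U=(u_i)$ and $f=(f_i)$ vanishing outside $E$. The points of $\R^2\times\R^n$ are written $y=(x,z)$. Let $Y(x):=(x,U(x))$, and let $\mu$ be the image of $1_E\dx$ under $Y$. The next lemma contains all that we shall use about $\E$.

\begin{lemma}\label{lift}
There is a finite measure $\Gamma$ on $\overline E\times[-1,1]^n$, with values in the positive semidefinite matrices of order $2+n$, such that $\Gamma^{xx}=A(x)\mu$ with $0\le A\le I$, and
\begin{equation}\label{eqn}
\int\nabla F\cdot d\Gamma_i=\int f_i\,F\circ Y\dx\qquad\forall F\in C^1(\R^{2+n}).
\end{equation}
Here $\Gamma_i$ is the column of $\Gamma$ which corresponds to the variable $z_i$.
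\end{lemma}

\begin{proof}
The components of $Y$ have finite energy. Consider the images of the measures $|Y(x')-Y(x)|^2\Pi_t$ under
$$(x,x')\mapsto(y,y',\theta):=\Bigl(Y(x),Y(x'),\frac{Y(x')-Y(x)}{|Y(x')-Y(x)|}\Bigr).$$
By (\ref{kernel}) they are bounded, so they converge weakly to a measure $\lambda$ along a sequence $t\to0$. Put $\partial F:=\int_0^1\nabla F(y+s(y'-y))\cdot\theta\,ds$. This function is continuous, hence
$$\E(F\circ Y,G\circ Y)=\int\partial F\,\partial G\,d\lambda\qquad\forall F,G\in C^1(\R^{2+n}).$$
We define $\Gamma:=\int\int_0^1\theta\otimes\theta\,\delta_{y+s(y'-y)}\,ds\,d\lambda$. The choice $G=z_i$ gives (\ref{eqn}).

Let $\phi,\psi\in C^1_c(\R^2)$ be nonnegative, with disjoint supports. Apply ($N_3$) to $\phi+\psi$, with $|\var|\le1$, $\var=1$ near the support of $\phi$, and $\var=-1$ near that of $\psi$. We get $\E(\phi,\psi)\ge0$. On the other hand $\partial\phi\,\partial\psi\le0$, with strict inequality where $\phi(x)\psi(x')>0$. Therefore $x=x'$ $\lambda$-a.e., and so the $x$-component $\theta^x$ of $\theta$ vanishes where $y\ne y'$. It follows that, for $v=F\circ Y$ and $\xi\in\R^2$,
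$$\E(v\cos\xi\cdot x)+\E(v\sin\xi\cdot x)=\E(v)+\int F^2\,(\xi\cdot\theta^x)^2d\lambda .$$
By ($N_3$) the left hand side is at most $(\sqrt{2\E(v)}+|\xi|\,\|v\|_2)^2$. Letting $|\xi|\to\infty$ in a fixed direction we obtain $\Gamma^{xx}\le I\mu$.
\end{proof}

Since $\Gamma$ is positive semidefinite, we can write
$$\Gamma^{zx}=\Sigma\mu,\qquad\Sigma=MA,\qquad\Gamma^{zz}=MAM^T\mu+V,\qquad V\ge0,$$
where $M$ is the product of $\Sigma$ and the pseudoinverse of $A$. We take $A$, $M$, $\Sigma$ Borel and equal to zero outside $E$. The rows of $M$ are denoted by $m_i$. The rows $\sigma_i=Am_i$ of $\Sigma$ are the \emph{fluxes} of the solutions. With $\hg F:=(\nabla_xF+M^T\nabla_zF)\circ Y$, we set for every Borel set $C\subset\R^2$
$$Q_C(F):=\int_{C\times\R^n}\nabla F\cdot d\Gamma\,\nabla F=\int_CA\hg F\cdot\hg F\dx+\int_{C\times\R^n}\nabla_zF\cdot dV\,\nabla_zF .$$
Let $e_i(C):=Q_C(z_i)$ and $e(C):=\sum_ie_i(C)$. Then $\int_C|\sigma_i|^2\dx\le e_i(C)$ and $e_i(\R^2)=\int f_iu_i\dx=\E(u_i)$.

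\begin{theorem}\label{approx}
For every $\e>0$ there are an open set $G$, contained in a square depending only on $E$, and a conductivity $a$ on $G$, such that $|G\triangle E|\le\e$ and, for every $i$,
\begin{itemize}
\item[($P$)] there is $\tilde u_i\in H^1(G)$ with $|\tilde u_i|\le1$, $\int_G|\tilde u_i-u_i|\dx\le\e$, and $\int_Ga\nabla\tilde u_i\cdot\nabla\tilde u_i\dx\le\E(u_i)+\e$;
\item[($F$)] $2\int_Gf_iw\dx\le\int_Ga\nabla w\cdot\nabla w\dx+\E(u_i)+\e$ for all $w\in H^1(G)$ with $|w|\le1$.
\end{itemize}
\end{theorem}

The proof occupies Sections \ref{cells}--\ref{glue}. To pass from conductivities to domains we use periodic homogenization.

\begin{lemma}\label{holes}
For every conductivity $a$ on $G$ there are smooth open sets $G_h\subset G$ with $|G\setminus G_h|\to0$ and $R_{G_h}\to R_{G,a}$ strongly.
\end{lemma}

\begin{proof}
By the continuity properties of $R_{G,a}$ we may assume that $G$ is smooth and that $a<I$ is constant on the squares of a grid. Consider one of its values, written in principal axes as ${\rm diag}(a_1,a_2)$. For $0<b<\tau/4$ and $t_1,t_2\in[\tau,1-\tau]$, remove from the plane the integer translates of the disjoint rectangles
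$$\{|x_1|\le b,\ |x_2-\tfrac12|\le t_1/2\},\qquad\{|x_2|\le b,\ |x_1-\tfrac12|\le t_2/2\}.$$
By symmetry the homogenized matrix is diagonal, and its entries $a_k^*$ are continuous in $(t_1,t_2)$. If $t_k=\tau$, integration along the lines which miss the holes gives $a_k^*\ge1-\tau-2b$. If $t_k=1-\tau$, we test the cell problem with the integer part of $x_k$, joined to $x_k$ near the lattice points by a logarithmic cut-off. This gives $a_k^*\le K/|\log\tau|$. For small $\tau$ the Poincar\'e--Miranda theorem provides $(t_1,t_2)$ with $a^*_k=a_k$.

Perforate each square by the corresponding pattern with period $s$, omitting the holes within distance $s$ of the grid or of $\partial G$. Let $G_s$ be the resulting set. By the classical homogenization theorem \cite{CS,MK}, $\|R_{G_s}g-u\|_{L^2(G_s)}\to0$, where $u$ solves the Neumann problem for $-\dive(a\nabla u)+\vartheta u=\vartheta g$ in $G$ and $\vartheta\ge1-4b$ is the volume fraction. We let $b\to0$, exhaust by smooth sets, and take a diagonal sequence.
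\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is clear that (a) implies (b). The forms $\E_{\Om_h}$ belong to $\mathcal N(\Om_h)$, and the three conditions pass to the limit along recovery sequences. So (b) implies (c).

Let us prove that (c) implies (a). Take $G$ and $a$ from Theorem \ref{approx}. The function $w:=R_{G,a}g_i$ satisfies $|w|\le1$ and minimizes
$$\Phi(w):=\int_G\bigl(a\nabla w\cdot\nabla w-2f_iw+|w-u_i|^2\bigr)dx .$$
By ($P$) we have $\Phi(w)\le\Phi(\tilde u_i)\le-\E(u_i)+K\e$. By ($F$) we have $\Phi(w)\ge-\E(u_i)-\e+\int_G|w-u_i|^2dx$. Hence $\|R_{G,a}g_i-R_\E g_i\|_2^2\le K\e$. We now choose a sequence $(g_i)$ which is total in $L^2(E)$, let $n\to\infty$ and $\e\to0$, and use Lemma \ref{holes}. This gives smooth sets with $|\Om_h\triangle E|\to0$ and $R_{\Om_h}g\to R_\E g$ for $g\in L^2(E)$. If $g$ vanishes on $E$, then $\|R_{\Om_h}g\|_2\le\|g1_{\Om_h}\|_2\to0$.

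Assume (a). Then (c) holds, and so does (i). For $k(s):=s\cos(t\sqrt{1/s-1})$, which is continuous on $[0,1]$, we have $k(R_{\Om_h})\to k(R_\E)$ strongly. As $R_\E$ has dense range in $L^2(E)$, the wave propagators converge strongly on $L^2(E)$. Property (ii) is classical for smooth domains, so (d) follows.

Finally assume (d); we must prove ($N_3$). Let $u$ be real and $|\xi|=1$. The function
$$\omega\mapsto\langle\cos(s\sqrt L)(e^{i\omega\xi\cdot x}u),e^{i\omega\xi\cdot x}u\rangle$$
is bounded by $\|u\|_2^2$, and by (ii) its Fourier transform is supported in $[-|s|,|s|]$. By Bernstein's inequality its $k$-th derivative is bounded by $|s|^k\|u\|_2^2$. The operator $e^{-tL}$ is the average of $\cos(s\sqrt L)$ for the Gaussian law of variance $2t$. Taking $k=2$, and then $k=4$ with $u=1$, we get
$$\int(\xi\cdot(x-x'))^2u(x)u(x')\,d\Pi_t\le\|u\|_2^2,\qquad\int|x-x'|^4d\Pi_t\le Kt|E| .$$
In particular $\int|x-x'|^2d\Pi_t\le2|E|$, so bounded functions of finite energy are stable under multiplication by $C^1_b$. For such a function $u$, the Cauchy--Schwarz inequality gives $\int|x-x'|^2|u(x)-u(x')|^2d\Pi_t\to0$, whence
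$$\limsup_{t\to0}\int(\xi\cdot(x-x'))^2u(x)^2d\Pi_t\le\|u\|_2^2 .$$
Apply this to $\psi_ku$, where $\sum\psi_k^2=1$ and $\nabla\var$ is almost constant on the support of each $\psi_k$. We obtain $\limsup\int|\var(x)-\var(x')|^2u(x)^2d\Pi_t\le\|u\nabla\var\|_2^2$. With (\ref{kernel}) and the triangle inequality this proves ($N_3$) for bounded $u$. The general case follows by truncation.
\end{proof}

\section{Cells and planar networks}\label{cells}

From here to Section \ref{glue} we fix $\eta\in(0,1/4)$.

\subsection{The response of a cell}
A \emph{cell} is an open set $C$ of diameter $d_C$, with piecewise smooth boundary, such that $C/d_C$ is a $K_0$-bi-Lipschitz image of $\D$. The absolute constant $K_0$ is fixed in Section \ref{glue}. A cell is \emph{admissible} if $\Gamma$ does not charge $\partial C\times\R^n$, $\Sigma\in L^2(\partial C)$, and
\begin{equation}\label{green}
Q_C(z_i,F)=\int_Cf_i\,F\circ Y\dx+\int_{\partial C}F\circ Y\,\sigma_i\cdot\nu\qquad\forall F\in C^1(\R^{2+n}).
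\end{equation}
By (\ref{eqn}) the divergence of the $L^2$ field $(F\circ Y)\sigma_i$ is a measure, and (\ref{green}) is the Gauss--Green formula for this field. It suffices to check it for countably many $F$. Hence almost every disc with a given centre is admissible.

Divide $\partial C$ into arcs $I_1,\dots,I_N$, in counterclockwise order, called \emph{electrodes}. We identify $p\in\R^N$ with the function equal to $p_l$ on $I_l$. The vector of the means of $u_i$ on the electrodes is denoted by $p^i$. It tends to $u_i$ in $L^2(\partial C)$ as the partition becomes fine.

We shall need several variants of $Q_C$, all of the form
\begin{equation}\label{Q}
\begin{split}
Q(F)={}&\int_C\hat A\hg F\cdot\hg F\dx+\int_{C\times\R^n}\nabla_zF\cdot d\hat V\,\nabla_zF\\
&+\int_C\hat c(x)\,|F(x,P_1(x))-F(x,P_2(x))|^2dx .
\end{split}
\end{equation}
Here $0\le\hat A\le A/\eta$, $0\le\hat V\le V$, $\hat c\ge0$, and $\hat c,P_1,P_2$ are bounded and measurable. The functions $F$ are of class $C^1$. In Section \ref{inactive} they will also be allowed to jump across $\R^2\times\partial O$, for one or two balls $O\subset\R^n$ such that this set is not charged by the measures in (\ref{Q}); gradients are then computed piecewise. With $\rho:=\eta d_C$, the \emph{response} of $Q$ is
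\begin{equation}\label{resp}
\Lambda(p):=\inf_F\Bigl\{Q(F)+\frac1\rho\int_{\partial C}|F\circ Y-p|^2\Bigr\}.
\end{equation}
By composition with a smooth contraction we may always require $|F|\le2\|p\|_\infty$.

\begin{theorem}\label{planar}
The form $\Lambda$ is the response of a planar network.
\end{theorem}

\begin{proof}
\emph{Step 1: the argument principle.} Clearly $\Lambda$ is a nonnegative quadratic form which vanishes on constants. Let $p\in\R^N$, $v_0\in\R$, and $v_l:=v_{l-1}+(\Lambda p)_l$, so that $v_N=v_0$. We claim that, if all $p_l$ and $v_l$ are nonzero, then
\begin{equation}\label{arg}
\sum_{l=1}^N\sgn p_l\,(\sgn v_l-\sgn v_{l-1})\ge0 .
\end{equation}

Let $(F_k)$ be a minimizing sequence in (\ref{resp}). It is a Cauchy sequence for the seminorm $\|G\|^2:=Q(G)+\rho^{-1}\int_{\partial C}|G\circ Y|^2$. Hence $\tau_k:=\hat A\hg F_k$ converges to some $\tau$ in $L^2(C)$, and $j_k:=(p-F_k\circ Y)/\rho$ converges to some $j$ in $L^2(\partial C)$. Moreover $\int_{I_l}j=(\Lambda p)_l$, and
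\begin{equation}\label{euler}
\Bigl|Q(F_k,G)-\int_{\partial C}j_k\,G\circ Y\Bigr|\le\e_k\|G\|\quad\text{for every }G,\qquad\e_k\to0 .
\end{equation}
Taking $G=G(x)$ we see that $\tau$ is divergence free, with normal trace $j$. So $\tau=\nabla^\perp v$ for some $v\in H^1(C)$ with tangential derivative $j$ on $\partial C$. We may assume that $v$ takes the values $v_{l-1}$, $v_l$ at the endpoints of $I_l$.

Let $v^k$ be smooth and converge to $v$ in $H^1(C)$. Let $\alpha$ be a smooth nondecreasing function, constant outside a bounded interval. The functions $G_k:=\alpha(F_k)\,\alpha'(v^k(x))$ have bounded seminorms. In $Q(F_k,G_k)$, every term in which $\alpha'(v^k)$ is not differentiated is nonnegative. Therefore
$$Q(F_k,G_k)\ge\int_C\alpha(F_k\circ Y)\,\alpha''(v^k)\,\tau_k\cdot\nabla v^k\dx .$$
The right hand side tends to zero, because $\tau_k\cdot\nabla v^k\to\nabla^\perp v\cdot\nabla v=0$ in $L^1(C)$. Since $j_k\,\alpha(F_k\circ Y)\le j_k\,\alpha(p)$, we deduce from (\ref{euler}) that
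$$0\le\int_{\partial C}j\,\alpha(p)\,\alpha'(v)=\sum_l\alpha(p_l)\bigl(\alpha(v_l)-\alpha(v_{l-1})\bigr).$$
Choosing $\alpha=\sgn$ outside a small interval we get (\ref{arg}).

\emph{Step 2: total nonnegativity.} Fix a cyclic labelling and $m<N$. For $x=(v_0,p_1,\dots,p_m)$ put $p_l=0$ for $l>m$, and let $Tx:=(v_N,v_{N-1},\dots,v_m)$. We claim that $\sch(Tx)\le\sch(x)$.

A small perturbation does not decrease $\sch(Tx)$. So we may assume, without changing $\sch(x)$, that $p_1,\dots,p_m$ and all $v_l$ are nonzero. Let $t_l:=\sgn v_l$. For $l>m$ replace $p_l$ by a nonzero number, so small that the signs $t_l$ do not change, and with sign opposite to that of $t_l-t_{l-1}$ when the latter is nonzero. Put $s_l:=\sgn p_l$ and $s_0:=t_0$. By (\ref{arg}) and summation by parts,
\begin{align*}
2\sch(Tx)=\sum_{l>m}|t_l-t_{l-1}|&\le\sum_{l=1}^ms_l(t_l-t_{l-1})\\
&=s_mt_m-1-\sum_{l=1}^m(s_l-s_{l-1})t_{l-1}\le2\sch(x).
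\end{align*}

The sign condition in (T1) is obvious if $v_0\ne0$, since $v_0$ is the first entry of both vectors. If it failed with $v_0=0$, we could give $v_0$ a small value with the sign of the first nonzero entry of $x$. This would increase $\sch(Tx)$ and not $\sch(x)$, contradicting the claim. Hence $T$ is totally nonnegative.

The first column of $T$ consists of ones, and $v_{l-1}-v_l=-(\Lambda p)_l$. Applying (T2) from the last row upwards we obtain the hypothesis of (T3).
\end{proof}

\subsection{Drawing a network with bounded conductivity}

\begin{lemma}\label{saddle}
Let $v\in C^\infty(\overline\D)$ satisfy $\det D^2v\le0$, and let $v'$ be its tangential derivative on $\partial\D$. Then
$$\int_\D|\nabla v|^2dx\le\int_{\partial\D}|v'|^2,\qquad\int_\D|\nabla v|\dx\le K\int_{\partial\D}|v'| .$$
\end{lemma}

\begin{proof}
We have $2\det D^2v=\dive\dive(\nabla v\otimes\nabla v-|\nabla v|^2I)$. Two integrations by parts give
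$$\int_\D(1-|x|^2)\det D^2v\dx=\int_\D|\nabla v|^2dx-\int_{\partial\D}|v'|^2,$$
which proves the first inequality. The graph of $v$ is a disc of nonpositive curvature, so it satisfies the Euclidean isoperimetric inequality \cite{BR}. Hence $4\pi\int_\D|\nabla v|\dx\le(2\pi+\int_{\partial\D}|v'|)^2$, and the second inequality follows by homogeneity.
\end{proof}

\begin{lemma}\label{draw}
Let $\Lambda$ be the response of a planar network and let $\e>0$. Let $H_1,\dots,H_N$ be disjoint closed arcs of $\partial\D$ in cyclic order, and let $\pi_l$ be a bounded probability density on $H_l$. There is a smooth positive definite matrix field $b$ on $\overline\D$ with the following properties.
\begin{itemize}
\item[(i)] For every $p$ there is $w\in H^1(\D)$, equal to $p_l$ on $H_l$, with $\int_\D b\nabla w\cdot\nabla w\dx\le\Lambda(p)+\e|p|^2$.
\item[(ii)] For every $q$ there is a divergence free field $\tau$ with normal trace $j:=\sum_l(\Lambda q)_l\pi_l$, such that $\int_\D b^{-1}\tau\cdot\tau\dx\le\Lambda(q)$ and, for every $\xi\in\R^2$,
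$$\int_\D|\tau-\xi|^2dx\le\int_{\partial\D}|j-\xi\cdot\nu|^2,\qquad\int_\D|\tau-\xi|\dx\le K\int_{\partial\D}|j-\xi\cdot\nu| .$$
\end{itemize}
\end{lemma}

\begin{proof}
Thicken the network to a Lipschitz set. The vertices become disjoint topological discs, and that of the boundary node $l$ meets $\partial\D$ in $H_l$. An edge of conductance $c$ becomes a bi-Lipschitz image of the unit square, on which we let $b$ be the push-forward of $cI$. Put $b=kI$ on the vertices and $b=I/k$ on the rest of $\D$.

A harmonic function on the network gives a function which is constant on the vertices and affine on the squares. We extend it to $\D$ by an operator independent of $k$. Its current gives a uniform field on each square, which by Kirchhoff's law extends to the vertices as a divergence free field with normal trace $j$ on $\partial\D$. We extend this field by zero. For large $k$ these functions and fields satisfy the two energy bounds with an arbitrarily small error, which for the fields is relative to $\Lambda(q)$. They form finite-dimensional spaces, so this remains true after mollification of $b$. Multiplying $b$ by a number close to one, we obtain (i) and the first bound in (ii).

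Now take for $\tau$ the field of least energy with normal trace $j$. Then $\tau=\nabla^\perp v$ and $\dive(b^*\nabla v)=0$, where $b^*:=b/\det b$. Let $\Phi$ solve the same equation componentwise, with $\Phi(x)=x$ on $\partial\D$. By the Rad\'o--Kneser--Choquet theorem for variable coefficients \cite{BMN}, $\Phi$ is a diffeomorphism of $\overline\D$. We replace $b$ by its push-forward under $\Phi$, which does not affect the energy bounds. The coordinates are now solutions, so the equation becomes $b^*:D^2v=0$. Hence $\det D^2v\le0$. The remaining inequalities follow from Lemma \ref{saddle}, applied to $v$ minus a linear function, after approximating $j$ in $L^2$ by smooth data.
\end{proof}

The \emph{contact} $I_l'$ is the subarc of $I_l$ with the same midpoint and length $(1-\eta)|I_l|$. A \emph{filling} of $C$ is a Lipschitz open set $G\subset C$, containing a one-sided neighbourhood of every interior point of the contacts, together with a conductivity $a$ on $G$. For $w\in H^1(G)$ we put $\W(w):=\int_Ga\nabla w\cdot\nabla w\dx$, and we denote by $p(w)$ the vector of the means of $w$ on the contacts.

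\begin{lemma}\label{full}
Let $\Lambda$ be the response of a planar network whose boundary nodes are the electrodes of $C$, and let $\e>0$. There is a filling with $G=C$ such that the following hold, with $c=Kd_C$ in general and $c=r/(1-\eta)$ if $C$ is a disc of radius $r$.
\begin{itemize}
\item[(i)] For every $p$ and every $\zeta\in H^1(C)$ there is $w$, equal to $p_l+\zeta$ on $I'_l$, with $\W(w)\le\Lambda(p)+\e|p|^2+\int_C|\nabla\zeta|^2dx$.
\item[(ii)] For every $q$ there is a divergence free field $\tau$ with normal trace $j=\sum_l(\Lambda q)_l1_{I'_l}/|I'_l|$ and
$$\int_Ca^{-1}\tau\cdot\tau\dx\le\Lambda(q)+c\sum_l(\Lambda q)_l^2/|I_l| .$$
If $C$ is a disc, then $\int_C|\tau-\xi|\dx\le Kr\int_{\partial C}|j-\xi\cdot\nu|$ for every $\xi\in\R^2$.
\item[(iii)] For every $w$ with $|w|\le1$ there is $q$ with $\|q\|_\infty\le1$ and
$$\Lambda(q)+c^{-1}\int_{\partial C}|p(w)-q|^2\le\W(w).$$
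\end{itemize}
\end{lemma}

\begin{proof}
Transport Lemma \ref{draw} to $C$, by a dilation if $C$ is a disc, and put $a:=(b^{-1}+I)^{-1}$. This gives (ii). Property (i) follows from the inequality $a(\xi_1+\xi_2)\cdot(\xi_1+\xi_2)\le b\xi_1\cdot\xi_1+|\xi_2|^2$.

For (iii), let $p=p(w)$ and let $q$ minimize the left hand side. By truncation $\|q\|_\infty\le1$. The Euler equation is $|I_l|(p_l-q_l)=c(\Lambda q)_l$. So the minimum value $m$ equals both $p\cdot\Lambda q$ and the right hand side in (ii). Hence $m=\int_C\tau\cdot\nabla w\dx\le(m\W(w))^{1/2}$.
\end{proof}

At the price of a worse constant, we can attach prescribed areas to additional boundary nodes.

\begin{lemma}\label{thin}
Let $C$ be a disc of radius $r$ and let $\e>0$. Let $\Lambda'$ be the response of a planar network whose boundary nodes are the electrodes and some further nodes $\alpha$, called anchors, placed anywhere between them. Let $\omega_\alpha>0$ satisfy $\sum\omega_\alpha\le|C|$. There are a filling $(G,a)$ and disjoint sets $G_\alpha\subset G$, with
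$$(1-K\eta)\omega_\alpha\le|G_\alpha|\le\omega_\alpha,\qquad\Bigl|G\setminus\bigcup G_\alpha\Bigr|\le K\eta|C|,$$
such that the following hold with $c=K_\eta r$, where $K_\eta$ depends only on $\eta$.
\begin{itemize}
\item[(i)] For every $(p,p_\alpha)$ bounded by one there is $w$, equal to $p_l$ on $I'_l$ and to $p_\alpha$ on $G_\alpha$, with $\W(w)\le\Lambda'(p,p_\alpha)+\e$.
\item[(ii)] If $|w|\le1$ and $w_\alpha$ is the mean of $w$ on $G_\alpha$, there is $(q,q_\alpha)$ bounded by one with
$$\Lambda'(q,q_\alpha)+\frac1c\int_{\partial C}|p(w)-q|^2+\frac1{cr}\sum_\alpha\omega_\alpha(w_\alpha-q_\alpha)^2\le\W(w).$$
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may assume $C=\D$. Choose disjoint angular intervals, in the cyclic order of the boundary nodes, of length $\eta(1-\eta)|I_l|$ for the electrodes and $2(1-\eta)^2\omega_\alpha$ for the anchors. The set $G$ consists of the disc $\eta\D$, of the sectors over these intervals between the radii $\eta$ and $1-\eta$, and of channels joining the sector of each electrode to its contact. In the channels the angular endpoints are interpolated linearly in the radius, so the channels are disjoint. The sets $G_\alpha$ are the sectors of the anchors.

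On $\eta\D$ we take $a=(b^{-1}+I)^{-1}$, with $b$ given by Lemma \ref{draw}, and elsewhere $a=I$. Extending potentials by constants we get (i). A unit current is carried from $I'_l$ to $\eta\D$ by a field of size at most $K_\eta/|I_l|$ on a set of area at most $K|I_l|$. A unit current produced uniformly in $G_\alpha$ is carried to $\eta\D$ by a radial field of size at most $K_\eta/\omega_\alpha$. Together with Lemma \ref{draw}(ii), this shows that every current $g$ in the range of $\Lambda'$ is carried by a field whose energy exceeds that in the network by at most $c\sum g_l^2/|I_l|+c\sum g_\alpha^2/\omega_\alpha$. Now (ii) follows as in Lemma \ref{full}(iii).
\end{proof}

\section{Local replacement}\label{active}

\begin{definition}
An admissible cell $C$ is \emph{replaceable with error} $\delta$ if, for every sufficiently fine partition into electrodes, there is a filling $(G,a)$ such that $|G\triangle(E\cap C)|\le\delta$ and, for every $i$,
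\begin{itemize}
\item[($P_C$)] there is $\tilde u_i\in H^1(G)$, equal to $p^i_l$ on $I_l'$, with $|\tilde u_i|\le1$, $\int_G|\tilde u_i-u_i|\dx\le\delta$, and $\W(\tilde u_i)\le e_i(C)+\delta$;
\item[($F_C$)] for every $w\in H^1(G)$ with $|w|\le1$,
$$2\int_Gf_iw\dx+2\int_{\partial C}p(w)\,\sigma_i\cdot\nu\le(1+\eta)\W(w)+e_i(C)+\delta .$$
\end{itemize}
\end{definition}

The bound $|\tilde u_i|\le1$ can always be enforced by truncation. We shall use Young's inequality in the form
\begin{equation}\label{young}
\begin{split}
2\int_{\partial C}(p-F\circ Y)\,\sigma_i\cdot\nu\le{}&\frac1\rho\int_{\partial C}|F\circ Y-q|^2+\frac1c\int_{\partial C}|p-q|^2\\
&+(\rho+c)\int_{\partial C}(\sigma_i\cdot\nu)^2 .
\end{split}
\end{equation}

The first result is crude, but its error does not involve $e(C)$. It will take care of the singular part of the energy.

\begin{lemma}\label{crude}
Every admissible cell is replaceable with error $K|C|+Kd_C\int_{\partial C}|\Sigma|^2$.
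\end{lemma}

\begin{proof}
Apply Theorem \ref{planar} and Lemma \ref{full} to the response of $Q_C$. The choice $F=z_i$ gives $\Lambda(p^i)\le e_i(C)+\rho^{-1}\int_{\partial C}|u_i-p^i|^2$, and ($P_C$) follows. Given $w$, take $q$ from Lemma \ref{full}(iii), and $F$ almost optimal for $\Lambda(q)$, with $|F|\le2$. Then ($F_C$) follows from (\ref{green}), (\ref{young}), and the inequality $2Q_C(z_i,F)\le Q_C(F)+e_i(C)$.
\end{proof}

\begin{theorem}\label{local}
Almost every $x_0\in\R^2$ is the centre of arbitrarily small admissible discs $C$ which are replaceable with error $K\eta(|C|+e(C))$.
\end{theorem}

We may assume that $x_0$ is an $L^2$ Lebesgue point of $1_E$, $U$, $f$, and $\Sigma$, and that $e(C)=O(r^2)$ for $C=B(x_0,r)$. By integration in polar coordinates there is a sequence of admissible radii $r\to0$ with
$$\int_{\partial C}\bigl(|U-U(x_0)|^2+|\Sigma-\Sigma(x_0)|^2\bigr)=o(r).$$
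The symbols $o$ and $O$ refer to this sequence. They may depend on $x_0$ and $\eta$. They are uniform in the test functions, and in all partitions finer than a threshold depending on $r$. An \emph{almost minimizer} attains an infimum such as (\ref{resp}) up to $o(r^2)$, and is bounded by twice the supremum of the data. The parameter $\e$ of Lemmas \ref{full} and \ref{thin} is chosen last, so that its contribution is $o(r^2)$.

\begin{proof}[Proof of Theorem \ref{local} when $\Sigma(x_0)\ne0$]
\emph{Step 1: the network.} Lemma \ref{full} adds a unit resistance to the network, so we first subtract almost as much. Let $t:=1-\eta$ and $\hat A:=A(I-tA)^{-1}$. Then $A\le\hat A\le A/\eta$, and
\begin{equation}\label{hatA}
\hat A(m_i-t\sigma_i)=\sigma_i,\qquad\hat A(m_i-t\sigma_i)\cdot(m_i-t\sigma_i)=Am_i\cdot m_i-t|\sigma_i|^2 .
\end{equation}
Let $Q$ be given by (\ref{Q}) with this $\hat A$, with $\hat V=V$, and with $\hat c=0$. Let $\Lambda$ be its response, and take the filling of Lemma \ref{full}. As $x_0\in E$, we have $|C\setminus E|=o(r^2)$.

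\emph{Step 2: the potentials.} Let $\xi_i:=t\sigma_i(x_0)$. There is $\zeta$, constant on each contact, such that $\zeta-\xi_i\cdot x\to0$ in $H^1(C)\cap L^\infty(C)$ as the partition becomes fine. Indeed, linear interpolation between the contacts gives a boundary difference which is uniformly small and uniformly Lipschitz, and we cut it off in a thin collar. By (\ref{hatA}),
$$\Lambda\bigl((p^i_l-\zeta|_{I_l'})_l\bigr)\le Q(z_i-\xi_i\cdot x)+o(r^2)=e_i(C)-t|\sigma_i(x_0)|^2|C|+o(r^2).$$
So Lemma \ref{full}(i) gives $\tilde u_i$ with the required contact values and $\W(\tilde u_i)\le e_i(C)+o(r^2)$.

\emph{Step 3: the lower bound.} Let $|w|\le1$, $p:=p(w)$, and $\W:=\W(w)$. Take $q$ from Lemma \ref{full}(iii), and an almost minimizer $F$ for $\Lambda(q)$. By (\ref{hatA}),
$$2Q_C(z_i,F)\le Q(F)+e_i(C)-t\int_C|\sigma_i|^2dx .$$
Moreover $r\int_{\partial C}(\sigma_i\cdot\nu)^2=\int_C|\sigma_i|^2dx+o(r^2)$ and $\rho+c\le(1+K\eta)r$. Hence (\ref{green}) and (\ref{young}) yield
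\begin{equation}\label{low}
2\int_Cf_i\,F\circ Y\dx+2\int_{\partial C}p\,\sigma_i\cdot\nu\le\W+(1+K\eta)e_i(C)+o(r^2).
\end{equation}

\emph{Step 4: the distribution of area.} Fix $k$ with $\xi:=\sigma_k(x_0)\ne0$, and put
$$\ell(x):=\xi\cdot(x-x_0)/|\xi|^2,\qquad\mathsf m(p):=\int_{\partial C}\ell\,p\,\xi\cdot\nu .$$
Note that $|\ell|\le r/|\xi|$ in $C$. We claim that
\begin{gather}
\Bigl|\int_CF\circ Y\dx-\mathsf m(p)\Bigr|\le o(1)(r^2+\W),\label{m1}\\
\Bigl|\int_Cw\dx-\mathsf m(p)\Bigr|\le K\eta r^2+o(1)(r^2+\W).\label{m2}
\end{gather}
Formula (\ref{green}), applied to $\ell F$, gives
$$\int_CF\circ Y\,\sigma_k\cdot\nabla\ell\dx=\int_{\partial C}\ell\,F\circ Y\,\sigma_k\cdot\nu+O(r)(r^2+\W).$$
We may replace $\sigma_k$ by $\xi$, with error $o(r^2)$. Since $\int_{\partial C}|F\circ Y-p|^2\le Kr(\W+r^2)$, we obtain (\ref{m1}).

To prove (\ref{m2}), let $g_l:=\int_{I_l}\sigma_k\cdot\nu$. By (\ref{green}) and (\ref{resp}),
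$$g\cdot p'\le Kr^2\|p'\|_\infty+O(r)\Lambda(p')^{1/2}\qquad\forall p'\in\R^N .$$
By duality there is $q'$ with $\Lambda(q')=O(r^2)$ and $\sum_l|g_l-(\Lambda q')_l|\le Kr^2$. Let $\tau$ and $j$ correspond to $q'$ in Lemma \ref{full}(ii). Then
$$\int_{\partial C}|j-\xi\cdot\nu|\le K\eta|\xi|r+o(r),\qquad\text{so}\qquad\int_C|\tau-\xi|\dx\le K\eta|\xi|r^2+o(r^2).$$
The choice $F=0$ shows that $\Lambda(p')\le\rho^{-1}\int_{\partial C}|p'|^2$. Therefore $\sum_l(\Lambda q')_l^2/|I_l|\le\Lambda(q')/\rho$, and $\int_Ca^{-1}\tau\cdot\tau\dx=O(r^2)$. Now consider the identity
$$\int_{\partial C}\ell\,w\,j=\int_Cw\,\tau\cdot\nabla\ell\dx+\int_C\ell\,\tau\cdot\nabla w\dx .$$
The last term is $O(r)(r^2+\W)$. On the left we may replace $w$ by $p$, since the partition is fine. Replacing $j$ by $\xi\cdot\nu$ and $\tau$ by $\xi$ we obtain (\ref{m2}).

As $x_0$ is a Lebesgue point of $f$, property ($F_C$) follows from (\ref{low}), (\ref{m1}), and (\ref{m2}). Finally apply (\ref{m2}) to $w=|\tilde u_i-u_i(x_0)|/2$. Here $\W=O(r^2)$ and $|\mathsf m(p)|\le r\int_{\partial C}|u_i-u_i(x_0)|=o(r^2)$. So $\int_C|\tilde u_i-u_i|\dx\le K\eta|C|$, which completes ($P_C$).
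\end{proof}

\section{The case of vanishing flux}\label{inactive}

A field may have nonzero divergence on a set of positive measure on which it vanishes. We must therefore allow for sources at points where $\Sigma=0$. To see how they are connected with the rest of the medium, we use the following substitute for Moore's theorem.

\begin{lemma}\label{triod}
Let $\tau_1,\tau_2,\tau_3\in L^2(\R^2,\R^2)$ have compact support, and assume that at almost every point at most one of them is nonzero. Assume that each $\dive\tau_k$ is a finite measure, and let $d_k$ be the density of its absolutely continuous part. Then $d_1d_2d_3=0$ a.e.
\end{lemma}

\begin{proof}
Otherwise, after changes of sign, $d_1,d_2,d_3>0$ on a set of positive measure. By Smirnov's theorem \cite{Smi}, $\tau_k$ is the sum of a divergence free field and of a superposition of oriented simple arcs, with no cancellation either in the field or in its divergence. The initial points of the arcs are distributed according to $(\dive\tau_k)^+$, and each arc has distinct endpoints. Hence there are a disc $B$, a set $X\subset B$ of positive measure, and $\kappa>0$ such that, for each $k$, the arcs which start in $X$ and end outside $2B$ have initial density at least $\kappa$ on $X$. Keeping a suitable fraction of them does not increase $|\tau_k|$. So we may assume that
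$$\dive\tau_1=\dive\tau_2=\dive\tau_3=\kappa1_X\quad\text{in }2B .$$

Write $\tau_1-\tau_3=\nabla^\perp v_1$ and $\tau_2-\tau_3=\nabla^\perp v_2$, with $\Psi:=(v_1,v_2)\in H^1(2B,\R^2)$. Since at most one field is nonzero at each point, $\tau_k\cdot\nabla v_1=\tau_k\cdot\nabla v_2=0$ a.e. Thus $\dive(\psi(\Psi)\tau_k)=\kappa\psi(\Psi)1_X$ for every $\psi\in C^1_c(\R^2)$. For almost every circle $S$ concentric with $B$ and contained in $2B\setminus B$, setting $j_k:=\tau_k\cdot\nu$, we get
$$\int_S\psi(\Psi)\,j_1=\int_S\psi(\Psi)\,j_2=\kappa\int_X\psi(\Psi)\dx\qquad\forall\psi .$$
So the images under $\Psi$ of $j_1\mathcal H^1$ and $j_2\mathcal H^1$ are the same nonzero measure.

We may also assume that $\Psi$ is absolutely continuous on $S$, with derivative $(j_1-j_3,j_2-j_3)$, and that at most one $j_k$ is nonzero at almost every point of $S$. By the area formula both images are absolutely continuous with respect to length on the rectifiable set $\Psi(S)$. The first is concentrated where the tangent to $\Psi(S)$ is horizontal, and the second where it is vertical. This is a contradiction.
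\end{proof}

Write $\Gamma^{zz}=\int\delta_x\otimes\gamma_x\dx+\Gamma^s$, where the projection of $|\Gamma^s|$ on $\R^2$ is singular. The next lemma says that the fibre $\gamma_x$ acts as a star of at most three resistors, which leads the source to one or two \emph{ends}.

\begin{lemma}\label{star}
For a.e.\ $x$ with $\Sigma(x)=0$ and $f(x)\ne0$ the following holds. The restriction $\gamma'_x$ of $\gamma_x$ to the complement of a suitable finite set satisfies
\begin{equation}\label{fib}
\int\nabla\psi\cdot d\gamma'_x=f(x)\,\psi(U(x))-\sum_{a=1}^kJ_a\,\psi(P_a)\qquad\forall\psi\in C^1(\R^n),
\end{equation}
where $k\in\{1,2\}$, the points $P_a\in[-1,1]^n$ are distinct, and the vectors $J_a\in\R^n$ are nonzero with sum $f(x)$. Moreover there are $P_0\in\R^n$ and $s_0,\dots,s_k\ge0$, with $s_1=0$ if $k=1$, such that
\begin{equation}\label{ohm}
U(x)-P_0=s_0f(x),\qquad P_0-P_a=s_aJ_a .
\end{equation}
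\end{lemma}

\begin{proof}
Define an $\R^n$-valued distribution on $\R^n$ by
$$\langle T_x,\psi\rangle:=\int\nabla\psi\cdot d\gamma_x-f(x)\psi(U(x)).$$
Testing (\ref{eqn}) with $\var(x)\psi(z)$, we see that $\dive(\psi(U)\sigma_i)$ is a measure whose absolutely continuous part has density $\langle T_x,\psi\rangle_i$. Functions $\psi$ with disjoint supports give fields to which Lemma \ref{triod} applies. Letting $\psi$ run through a countable family, we conclude that for a.e.\ $x$ the support of $T_x$ has at most two points.

Let $\gamma_x'$ be the restriction of $\gamma_x$ to their complement. If we replace $\gamma_x$ by $\gamma'_x$ in $T_x$, we get a distribution of order at most one supported in the same points. Since $\gamma_x'$ has no atom at such a point $P$, testing with $\e\psi((z-P)/\e)$ shows that no derivative of $\delta_P$ occurs. This proves (\ref{fib}), after discarding the points with $J_a=0$. The choice $\psi=1$ gives $\sum J_a=f(x)\ne0$, so $k\ge1$.

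Consider the infimum of $\int\nabla\psi\cdot d\gamma_x'\nabla\psi$ when $\psi$ is prescribed at the distinct points among $U(x),P_1,\dots,P_k$. It has the form (\ref{graph}), so it is the energy of a network with at most three nodes. By (\ref{fib}) the coordinate functions are minimizers, and the currents at the nodes are the coefficients in (\ref{fib}). If there are one or two nodes, (\ref{ohm}) is Ohm's law. If there are three, all three currents are nonzero, so at least two of the three conductances are positive. Then (\ref{ohm}) follows from the triangle--star transformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} when $\Sigma(x_0)=0$]
\emph{Step 1: reduction to a network.} Now $r\int_{\partial C}|\Sigma|^2=o(r^2)$. It is enough to find a planar network with anchors, with response $\Lambda'$ and $\sum\omega_\alpha=|C|1_E(x_0)$, such that
\begin{gather}
\Lambda'(p^i,u_i(x_0))\le e_i(C)+o(r^2),\label{goal1}\\
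2f_i(x_0)\sum_\alpha\omega_\alpha q_\alpha+2\int_{\partial C}q\,\sigma_i\cdot\nu\le(1+o(1))\Lambda'(q,q_\alpha)+e_i(C)+K\eta|C|\label{goal2}
\end{gather}
for all $(q,q_\alpha)$ bounded by one. In (\ref{goal1}) all anchors have the value $u_i(x_0)$. Indeed, the filling of Lemma \ref{thin} then satisfies ($P_C$) by (\ref{goal1}). It satisfies ($F_C$) by (\ref{goal2}) and Young's inequality, because $c\int_{\partial C}|\Sigma|^2+cr|C|=o(r^2)$.

If $f(x_0)=0$, we take the network which has the response of $Q_C$, and we add one isolated anchor when $x_0\in E$. Both inequalities follow as in Lemma \ref{crude}, since $\int_C|f|\dx=o(r^2)$. From now on $f(x_0)\ne0$, and we put $\bar q:=|C|^{-1}\sum\omega_\alpha q_\alpha$.

\emph{Step 2: removal of the stars.} With the ends ordered lexicographically, $k$, $P_a$, and $J_a$ are measurable functions of $x$. By Lusin's theorem, countably many compact sets, on each of which $k$ is constant and $P_a,J_a$ are continuous, cover almost all of $\{\Sigma=0,\,f\ne0\}$. So we may assume that $x_0$ is a density point of such a set $X$. Let $\Gamma^0$, $V^0$, $Q^0$, and $e^0_i(C)$ be obtained from $\Gamma^{zz}$, $V$, $Q_C$, and $e_i(C)$ by subtracting $\int_X\delta_x\otimes\gamma'_x\dx$. As $M=0$ on $X$, we have $0\le V^0\le V$. We write $P_a,J_a,s_a$ for the values at $x_0$.

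By the differentiation theorem we may assume that $|C|^{-1}\Gamma^0(C\times\cdot)$ converges weakly to the finitely supported measure $\gamma_{x_0}-\gamma'_{x_0}$. Using (\ref{fib}) with $\psi=z_i$, and (\ref{ohm}), we may also assume that
\begin{equation}\label{split}
e_i(C)=e^0_i(C)+|C|\Bigl(s_0f_i(x_0)^2+\sum_as_aJ_{a,i}^2\Bigr)+o(r^2).
\end{equation}
Fix $\hat s_a>s_a$, for $a=0,\dots,k$, such that replacing $s_a$ by $\hat s_a$ increases the bracket in (\ref{split}) by at most $\eta$.

Let $\delta=\delta(r)\to0$ so slowly that $|P_a(x)-P_a|<\delta$ on $X\cap C$ and
$$\delta^{-1}|\Gamma^0|\bigl(C\times\{\delta\le|z-P_a|\le2\delta\}\bigr)=o(r^2).$$
Then there is a ball $O_a=B(P_a,t_a)$, with $\delta<t_a<2\delta$, such that $t\mapsto|\Gamma^0|(C\times B(P_a,t))$ has derivative $o(r^2)$ at $t_a$. We may require that $U\notin\partial O_a$ a.e.\ in $C$ and a.e.\ on $\partial C$. From now on the functions $F$ may jump across $\R^2\times\partial O_a$. Put $F_a(x):=F(x,P_a(x))$, and let $\bar F_a$ be its mean on $X\cap C$. Subtract (\ref{fib}) from (\ref{green}), and approximate the jumps by radial cut-off functions. By the choice of $t_a$ we obtain
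\begin{equation}\label{green0}
Q^0(z_i,F)=|C|\sum_aJ_{a,i}\bar F_a+\int_{\partial C}F\circ Y\,\sigma_i\cdot\nu+o(r^2)\|F\|_\infty .
\end{equation}
In particular, if $|F|\le2$, then
\begin{equation}\label{green1}
2|C|\sum_aJ_{a,i}\bar F_a+2\int_{\partial C}q\,\sigma_i\cdot\nu\le Q^0(F)+\frac1\rho\int_{\partial C}|F\circ Y-q|^2+e_i^0(C)+o(r^2).
\end{equation}
Let $S_a$ be the set of electrodes on which the mean of $U$ belongs to $O_a$. For fine partitions
\begin{equation}\label{pure}
\frac1\rho\int_{\partial C}|1_{O_a}(U)-1_{S_a}|^2=o(r^2).
\end{equation}

\emph{Step 3: the ends are well connected to the electrodes.} We claim that, if $|F|\le3$,
\begin{equation}\label{poinc}
\int_{X\cap C}F_a^2\dx\le o(1)\Bigl(r^2+Q^0(F)+\frac1\rho\int_{\partial C}|F\circ Y|^2\Bigr).
\end{equation}
Choose $i$ with $J_{a,i}\ne0$. Replacing $z_i$ by $-z_i$ if necessary, assume $J_{a,i}>0$. The function $\psi:=\frac12-(z_i-P_{a,i})/(4\delta)$ lies in $[0,1]$ on $O_a$, and it is at least $\frac14$ at the points $P_a(x)$. We have
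$$\nabla(F^2\psi)=2F\psi\nabla F-\frac{F^2}{4\delta}\nabla z_i,$$
so Young's inequality gives $Q^0(z_i,F^2\psi1_{O_a})\le4\delta Q^0(F)$. Insert $F^2\psi1_{O_a}$ in (\ref{green0}). The boundary term is estimated by the Cauchy--Schwarz inequality and by $\rho\int_{\partial C}|\Sigma|^2=o(r^2)$. This proves (\ref{poinc}).

\emph{Step 4: one end.} Let $k=1$, so that $P_0=P_1$. Let $\Lambda$ be the response of $Q^0$. For $y\in\R$, define $\Lambda^+(q,y)$ by adding $\eta\int_{X\cap C}|F_1-y|^2dx$ inside the infimum (\ref{resp}). This form is of the type (\ref{graph}). Let $\kappa_j\ge0$ be the coefficient of $(q_j-y)^2$. By (\ref{poinc}) and (\ref{pure}), for small $r$,
$$\sum_j\kappa_j=\Lambda^+(0,1)\ge\frac\eta2|C|,\qquad\sum_{j\notin S_1}\kappa_j\le\Lambda^+(1-1_{S_1},0)=o(r^2).$$
Put $\omega_j:=|C|\kappa_j/\sum_l\kappa_l$. Take a planar network with response $\Lambda$. Next to each electrode with $\omega_j>0$ place an anchor with area $\omega_j$, joined to it by the conductance $\omega_j/\hat s_0$.

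We have $\Lambda(p^i)\le e_i^0(C)+o(r^2)$. All but $o(r^2)$ of the area is attached to $S_1$, where $|p^i_j-P_{1,i}|\le2\delta$. So (\ref{goal1}) follows from (\ref{ohm}) and (\ref{split}).

Given $(q,q_\alpha)$, let $y:=|C|^{-1}\sum\omega_jq_j$, the sum being over the electrodes. By convexity
$$\Lambda'(q,q_\alpha)\ge\Lambda(q)+|C|(\bar q-y)^2/\hat s_0 .$$
Let $F$ be an almost minimizer for $\Lambda^+(q,y)$, which is at most $\Lambda(q)+9\eta|C|$. Since $y$ minimizes $\Lambda^+(q,\cdot)$, we have $\bar F_1=y+o(1)$. As $J_1=f(x_0)$, inequality (\ref{goal2}) follows from (\ref{green1}), (\ref{split}), and
$$2f_i(x_0)(\bar q-y)\le(\bar q-y)^2/\hat s_0+\hat s_0f_i(x_0)^2 .$$

\emph{Step 5: two ends, the response.} Let $k=2$. Put $\hat c:=1/(\hat s_1+\hat s_2)$, and let $\Lambda$ be the response of
$$Q(F):=Q^0(F)+\hat c\int_{X\cap C}|F_1-F_2|^2dx .$$
Write $S:=S_1$ and $\phi:=\Lambda(1_S)$. On pairs consider the Hilbertian seminorm $\|(F,q)\|^2:=Q(F)+\rho^{-1}\int_{\partial C}|F\circ Y-q|^2$. By (\ref{pure}), $\|(1_{O_1},1_S)\|^2=\hat c|C|+o(r^2)$. If $F$ is an almost minimizer for $\Lambda(1_S)$, then (\ref{poinc}), applied to $F-1_{O_1}$, shows that $F_1\to1$ and $F_2\to0$ in mean. Hence
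\begin{equation}\label{phi}
\phi=\hat c|C|+o(r^2).
\end{equation}
Thus $(1_{O_1},1_S)$ is within $o(r)$ of the minimizing pair in the completion, and so
$$|\Lambda(1_S,q')-\langle(1_{O_1},1_S),(G,q')\rangle|\le o(r)\|(G,q')\|\qquad\text{for every pair }(G,q').$$
Let $\|q\|_\infty\le1$, and let $F$ be an almost minimizer for $\Lambda(q)$. We take $(G,q')=(F1_{O_1},q1_S)$, and then the complementary pair. Both have squared seminorm $O(r^2+\Lambda(q))$. We get
\begin{equation}\label{bal}
|\Lambda(1_S,q1_S)-\phi\bar F_1|+|\Lambda(1_S,q-q1_S)+\phi\bar F_2|\le o(1)(r^2+\Lambda(q)).
\end{equation}

\emph{Step 6: two ends, the anchors.} Take a planar network with response $\Lambda$, in which every component contains an electrode, and denote its energy by $\mathsf N$. Let $h$ be the harmonic function with boundary values $1_S$, extended affinely to the edges. Choose $\theta=\hat c\hat s_2+o(1)$ which is not the value of $h$ at a vertex. Subdivide the edges at the points where $h=\theta$, which we call \emph{cut points}.

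Take a thin regular neighbourhood in $\overline\D$ of the subgraph $\{h\ge\theta\}$, which meets the graph exactly in this subgraph. Its frontier consists of disjoint simple curves, which cross the graph exactly at the cut points. By the maximum principle a closed curve contains no cut point. So all cut points lie on arcs $\alpha$ which end on $\partial\D$ between the electrodes. Let $\phi_\alpha$ be the current of $h$ across $\alpha$. Then $\sum\phi_\alpha=\phi$, and we put $\omega_\alpha:=|C|\phi_\alpha/\phi$.

For each arc with $\phi_\alpha>0$ we contract its cut points, along the arc, to a single vertex. We use the remaining part of the arc as an edge of conductance $\omega_\alpha/\hat s_0$, leading to an anchor on $\partial\D$. The new network is planar. Let $\Lambda'$ be its response.

The function $\chi:=\min\{h/\theta,(1-h)/(1-\theta)\}$ equals $0$ at the electrodes and $1$ at the cut points, and it is harmonic elsewhere. The current which it sends into the electrode $j$ is
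$$\kappa_j:=\frac{(\Lambda1_S)_j}{1-\theta}\quad\text{if }j\in S,\qquad\kappa_j:=-\frac{(\Lambda1_S)_j}{\theta}\quad\text{if }j\notin S .$$
By (\ref{phi}) the sums of $\kappa_j$ over $S$ and over its complement are $|C|/\hat s_1+o(r^2)$ and $|C|/\hat s_2+o(r^2)$. The electrodes outside $S_1\cup S_2$ contribute at most $\Lambda(1-1_{S_1}-1_{S_2})/\theta$, which is $o(r^2)$ by (\ref{pure}).

Let us prove (\ref{goal1}). Write $\Lambda$ as in (\ref{graph}). The harmonic function with values $p$ at the electrodes and $y$ at all cut points has energy
$$\sum_{j<l}c'_{jl}(p_j-p_l)^2+\sum_j\kappa_j(p_j-y)^2 .$$
Here $0\le c'_{jl}\le c_{jl}$ by the maximum principle, and $c_{jl}'=0$ if exactly one of $j,l$ belongs to $S$. Take $p=p^i$ and $y=P_{0,i}$. The first sum is at most
$$\Lambda\bigl(p^i-P_{1,i}1_S-P_{2,i}(1-1_S)\bigr)\le e_i^0(C)+o(r^2),$$
as we see by testing with $z_i-P_{1,i}1_{O_1}-P_{2,i}(1-1_{O_1})$. The second sum is $|C|\sum_a(P_{a,i}-P_{0,i})^2/\hat s_a+o(r^2)$. The edges to the anchors add $|C|(u_i(x_0)-P_{0,i})^2/\hat s_0$. So (\ref{goal1}) follows from (\ref{ohm}) and (\ref{split}).

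Let us prove (\ref{goal2}). Let $w$ be harmonic on the new network, with boundary values $(q,q_\alpha)$. Let $y$ be the mean of its values at the contracted vertices, with weights $\omega_\alpha$. Regarding $w$ as a function on the old network, we have
$$\mathsf N(\chi)=\frac{\phi}{\theta(1-\theta)},\qquad\mathsf N(\chi,w)=\mathsf N(\chi)(y-\beta),\qquad\text{where}\quad\beta:=\frac{\sum_j\kappa_jq_j}{\mathsf N(\chi)}.$$
As $\chi$ is orthogonal to the harmonic extension of $q$ in the old network,
\begin{equation}\label{orth}
\Lambda'(q,q_\alpha)\ge\Lambda(q)+\frac{\phi\,(y-\beta)^2}{\theta(1-\theta)}+\frac{|C|(\bar q-y)^2}{\hat s_0}.
\end{equation}
Let $F$ be an almost minimizer for $\Lambda(q)$. By (\ref{bal}),
$$|C|\,|\beta-\theta\bar F_1-(1-\theta)\bar F_2|\le o(1)(r^2+\Lambda(q)).$$
The numbers $y$, $\beta$, and $\bar F_a$ are bounded, and for $\theta=\hat c\hat s_2$ we have the identity
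$$\hat c(\bar F_1-\bar F_2)^2+\frac{\hat c\,(y-\theta\bar F_1-(1-\theta)\bar F_2)^2}{\theta(1-\theta)}=\sum_{a=1}^2\frac{(y-\bar F_a)^2}{\hat s_a}.$$
Therefore (\ref{phi}) and (\ref{orth}) give
\begin{multline*}
Q^0(F)+\frac1\rho\int_{\partial C}|F\circ Y-q|^2+|C|\Bigl(\frac{(\bar q-y)^2}{\hat s_0}+\sum_a\frac{(y-\bar F_a)^2}{\hat s_a}\Bigr)\\
\le(1+o(1))\Lambda'(q,q_\alpha)+o(r^2).
\end{multline*}
Since $f(x_0)=J_1+J_2$, we can write
$$f_i(x_0)\bar q=\sum_aJ_{a,i}\bar F_a+f_i(x_0)(\bar q-y)+\sum_aJ_{a,i}(y-\bar F_a).$$
We estimate the first term by (\ref{green1}) and the others by Young's inequality. By (\ref{split}) the result is (\ref{goal2}).
\end{proof}

\section{Construction of the approximating medium}\label{glue}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $D$ be an open square containing $\overline E$. By Theorem \ref{local} and Vitali's covering theorem, there are finitely many discs in $D$, with disjoint closures, which are replaceable with error $K\eta(|C|+e(C))$, and whose complement $D_0$ in $D$ satisfies
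$$|D_0|+\int_{D_0}|\Sigma|^2dx\le\eta .$$

We divide the exterior of the discs into cells. For small $s$, take a maximal $s$-separated subset of the set of points at distance at least $s$ from the discs. Translate its Voronoi diagram by a vector of length less than $s/10$, and remove the closed discs from each polygon. Each resulting set has diameter at most $6s$ and is star-shaped with respect to a disc of radius $s/2$. Hence it is a cell for an absolute constant $K_0$. We keep the cells which meet $D$.

For almost every translation these cells are admissible. Indeed, by the admissibility of the discs, the restriction of $(F\circ Y)\sigma_i$ to their exterior has a measure as divergence, so the Gauss--Green formula holds for it on almost every translate of a polygon. Averaging over the translations, we find one for which
$$\sum_Cd_C\int_{\partial C}|\Sigma|^2\le K\int_{D_0}|\Sigma|^2dx+O(s).$$
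The sum is over the new cells, and $O(s)$ accounts for the circles. Their total area is at most $|D_0|+O(s)$. By Lemma \ref{crude}, for small $s$ they are replaceable with total error $K\eta$.

Divide the union of all the boundaries into arcs, finely enough for all the cells and discs, so that adjacent cells share their electrodes and contacts. Let $G$ be the union of the fillings and of the relative interiors of the shared contacts, and let $a$ be the conductivity of the fillings. Then $G$ is open.

The functions $\tilde u_i$ of ($P_C$) agree on the contacts, so they define an element of $H^1(G)$. If $w\in H^1(G)$, its mean on a contact is the same from both sides. So the boundary terms cancel when we add the inequalities ($F_C$); on the outer boundary $\Sigma=0$. We have $\sum_Ce_i(C)=\E(u_i)$, and the sum of the errors is at most $K\eta(1+|D|+e(\R^2))$. Finally, ($F$) is trivial when the energy of $w$ exceeds $4|E|$, so the factor $1+\eta$ in ($F_C$) costs at most $4\eta|E|$. It remains to choose $\eta$ small.
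\end{proof}

\section{Convergence in the Hausdorff complementary topology}

\begin{proof}[Proof of Theorem \ref{intro2}]
\emph{Step 1: the form of the limit.} Under the hypotheses, $|\Om_h\triangle\Om|\to0$ and every compact subset of $\Om$ is eventually contained in $\Om_h$ (see \cite[Section 3]{DEP}). For bounded $g$, the functions $R_{\Om_h}g$ are bounded in $L^\infty$ and in $H^1_{\rm loc}(\Om)$, hence relatively compact in $L^2(\R^2)$. So a subsequence of $\E_{\Om_h}$ converges in the sense of Mosco to a form $\E$.

If $v_h\to v$ in $L^2$ with bounded energies, then $v\in H^1(\Om)$ and $d_h:=\nabla v_h1_{\Om_h}-\nabla v1_\Om$ tends to zero weakly in $L^2$. Therefore $\B(v):=\E(v)-\int_\Om|\nabla v|^2dx$ is the least value of $\liminf\|d_h\|_2^2$ over such sequences. This form is lower semicontinuous on $H^1(\Om)$, and it vanishes on constants and on $H^1_0(\Om)$. Passing from $v_h$ to $\var v_h$ multiplies $d_h$ by $\var$, up to a term which tends to zero strongly. Passing to $T(v_h)$, for a smooth contraction $T$ with $T(0)=0$, multiplies it in the same sense by $T'(v_h)$. Hence $\B$ is a boundary form.

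\emph{Step 2: the converse.} Let $\B$ be a boundary form and put $\E:=\E_\Om+\B$. Then $\E\in\mathcal N(\Om)$. Let $\Om_h$ be given by Theorem \ref{main}(a). We have to modify these sets so that they converge in the Hausdorff complementary topology.

Let $u_h\to u$ be a recovery sequence, with $\E(u)<+\infty$. Every $\var\in C^1_c(\Om)$ is its own recovery sequence. Consequently, for $\psi\in C^1_c(\Om)$,
$$\int_{\Om_h}\nabla(\psi u_h)\cdot\nabla\var\dx\to\E(\psi u,\var)=\int_\Om\nabla(\psi u)\cdot\nabla\var\dx .$$
Taking $\var$ linear on the support of $\psi$, we see that $d_h:=\nabla u_h1_{\Om_h}-\nabla u1_\Om$ tends to zero weakly.

Let $\Om'\subset\subset\Om$, and choose $0\le\psi\le1$ with $\psi=1$ near $\overline{\Om'}$. The gradient of $\psi u+(1-\psi)u_h$ on $\Om_h\cup\Om'$ is $\nabla u+(1-\psi)d_h$, up to a term which tends to zero in $L^2$. So the upper limit of its energy is at most $\int_\Om|\nabla u|^2dx+\lim\|d_h\|_2^2=\E(u)$. The lower bound in the Mosco convergence is preserved, because we add sets of vanishing area. Thus $\E_{\Om_h\cup\Om'}$ still converges to $\E$.

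By a diagonal argument we may assume that every compact subset of $\Om$ is eventually contained in $\Om_h$. We then remove a finite $1/h$-dense subset of $\Om_h\setminus\Om$, which does not change $H^1(\Om_h)$. The resulting sets converge to $\Om$ in the Hausdorff complementary topology.
\end{proof}

\begin{remark}
A boundary form need not be an integral of jumps. Let $Z\subset[0,1]$ be the middle-thirds Cantor set, let $\lambda$ be the Cantor measure, and let $\Om:=((0,1)\setminus Z)\times(0,1)$. If the distributional derivative of $u$ with respect to $x_1$ in $(0,1)^2$ has the form $\partial_1u\dx+\beta\,d\lambda\,dx_2$, put $\B(u):=\iint\beta^2d\lambda\,dx_2$. Otherwise put $\B(u):=+\infty$. This is a boundary form, so by Theorem \ref{intro2} it is produced by a sequence of Neumann problems. Yet the functions of finite energy are continuous on almost every horizontal line.
\end{remark}

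\end{document}
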